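\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ve}{\varepsilon}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\hist}{hist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\title{On the Moments, Summands, and Learning of\\ High-Dimensional Poisson Multinomial Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $(n,k)$-\emph{Poisson Multinomial Distribution} (PMD) is the law of the histogram formed by $n$ balls that fall independently into $k$ bins, each according to its own distribution. We show that every $(n,k)$-PMD can be learned to total variation distance $\ve$ in time $\exp(n^{1/3}\polylog(nk/\ve))$. No assumption is made on the parameters. Earlier algorithms take time at least exponential in $\min(n,k)$.

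The algorithm rests on a dimension-free structural result: the moments of degree $\polylog(n/\delta)/\delta$ of the histogram determine the distribution of \emph{every} ball, up to relabeling, to Hellinger distance $\delta$. We recover these $n$ distributions from samples in time $\exp(\polylog(nk/\delta)/\delta)$, and give a sample lower bound that matches this up to the polylogarithmic factor. We also show that $\tilde\Theta(\sqrt n)$ is the degree of moments needed to determine a PMD in total variation distance. Our learner is therefore faster than one that lists enough moments to determine the distribution.
\end{abstract}

\section{Introduction}

Throw $n$ balls independently into $k$ bins, the $i$th according to a distribution $p_i$, and record only how many land in each bin. The law of this histogram is an $(n,k)$-Poisson Multinomial Distribution (PMD), and we call $p_1,\dots,p_n$ its \emph{rows}. PMDs describe vote counts, the aggregate play in anonymous games, and shuffled reports from a heterogeneous population.

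Daskalakis, Kamath and Tzamos~\cite{DKT15} showed that $\poly(k/\ve)$ samples suffice to learn a PMD, and the follow-up works~\cite{DDKT16,DKS16a} gave efficient algorithms when $k$ is a constant. Here we allow $k$ to be as large as $n$, or much larger, and ask:
\begin{enumerate}
\item What do the low-degree moments of a PMD determine, when there is no bound on the dimension? How many are needed to determine the distribution?\label{q1}
\item Can the individual rows be recovered from samples of the histogram? At what cost?\label{q2}
\item Can a PMD be learned in less than exponential time when $n$ and $k$ are both large?\label{q3}
\end{enumerate}

\paragraph{Structure of PMDs}
Moment matching underlies the smallest known covers of PMDs~\cite{DKT15,DDKT16,DKS16a}, following work of Roos~\cite{Roos02}. In these results the rows are first sorted into groups, moments are matched within each group, and the degree grows with $k$. A sample of the histogram does not reveal the groups.

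There is also a literature on recovering a set of parameters from its moments. On an interval, moments of degree $d$ determine a measure to transportation distance $O(1/d)$, by Jackson's theorem~\cite{KV17}. The multivariate versions lose factors polynomial in the dimension~\cite{LRSS15,TKV17}. Our answer to Question~\ref{q1} keeps the one-dimensional rate in every dimension, up to logarithmic factors. It holds in Hellinger distance, and for every row rather than on average. Say that two lists of $n$ distributions are \emph{$\delta$-matched} if they can be paired so that each pair is within Hellinger distance~$\delta$.

\begin{theorem}[PMD Structure]\label{thm:structure}
For all $n,k\ge2$ and $\delta\in(0,1/2]$, if two $(n,k)$-PMDs have the same moments up to degree $C\log^{10}(n/\delta)/\delta$, then their rows are $\delta$-matched. Here $C$ is an absolute constant.
\end{theorem}

Together with an example, this settles the second part of Question~\ref{q1} up to logarithmic factors.

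\begin{theorem}[Number of Moments]\label{thm:moments}
(a) Two $(n,k)$-PMDs with the same moments up to degree $C\sqrt n\log^{10}(n/\ve)/\ve$ are $\ve$-close in total variation distance.
(b) For all large $n$, there are two $(n,O(\sqrt n))$-PMDs with the same moments up to degree $\Omega(\sqrt n)$ whose total variation distance is at least $0.99$.
\end{theorem}

\paragraph{Recovering the Summands}
Question~\ref{q2} is delicate even for $k=2$, where accuracy $\delta$ can require $2^{\Omega(1/\delta)}$ samples~\cite{DKS16b}. In high dimension, tensor decomposition methods need conditions such as linear independence of the rows. We show that in the worst case, high dimension costs only a polylogarithmic factor in the exponent.

\begin{theorem}[Row Recovery]\label{thm:rows}
For all $n,k\ge2$ and $\delta\in(0,1/2]$, there is an algorithm which, given samples from any $(n,k)$-PMD, uses
\[\exp\big(\polylog(nk/\delta)/\delta\big)\]
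samples and time, and with probability at least $0.95$ outputs $n$ distributions that are $\delta$-matched with the rows.
\end{theorem}

In particular, for $\delta=1/\polylog(nk)$ all rows of an arbitrary PMD are recovered in quasi-polynomial time.

\paragraph{Learning PMDs}
The learner of~\cite{DKT15} with $\poly(k/\ve)$ samples searches a cover, in time $2^{\poly(k/\ve)}$. Fourier methods give time $(k/\ve)^{O(k^2)}$~\cite{DDKT16} and $O(k^{6k}\log^{3k}(k/\ve)/\ve^2)\cdot\log n$~\cite{DKS16a}. The empirical distribution works with $O(\binom{n+k-1}{n}/\ve^2)$ samples. Each of these time bounds is at least exponential in $\min(n,k)$, and we know of no published algorithm that avoids this. Our main result answers Question~\ref{q3}.

\begin{theorem}[PMD Learning]\label{thm:learn}
For all $n,k\ge 2$ and $\ve\in(0,1/2]$, there is an algorithm which, given samples from any $(n,k)$-PMD $P$, uses
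\[\exp\big(n^{1/3}\polylog(nk/\ve)\big)\]
samples and time,\footnote{We count arithmetic operations and ignore rounding. No quantity is needed to a precision finer than an inverse polynomial in the stated running times.} and with probability at least $9/10$ outputs a distribution $\hat P$ with $\dtv(P,\hat P)\le\ve$. Within the same time bound one can sample from $\hat P$, and estimate its probability mass function to a factor $1\pm\ve$.
\end{theorem}

For $n$ balls in $n$ bins, this lowers the time from $2^{\Theta(n)}$ to $2^{\tilde O(n^{1/3})}$. We do not obtain polynomial time, and that question remains open. Our bound also depends on $n$, so the algorithm of~\cite{DKS16a} is faster once $n$ exceeds roughly $k^3$.

\paragraph{Additional Results: A Lower Bound for Recovery}
Theorem~\ref{thm:rows} is optimal up to the polylogarithmic factor in its exponent. Even for a small constant $\delta$, polynomially many samples do not suffice.

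\begin{theorem}[Recovery Lower Bound]\label{thm:lower}
Let $n^{-1/3}\le\delta\le1/30000$. For some $k=O(\log n)$, any algorithm that outputs a list $\delta$-matched with the rows of every $(n,k)$-PMD, with probability at least $2/3$, needs
$n^{\Omega(\log n/(\delta\log(1/\delta)))}$ samples.
\end{theorem}

\subsection{Approach}

\paragraph{Structure}
The moments of degree $d$ determine $\sum_i g(p_i)$ for every polynomial $g$ of degree $d$. We therefore look for polynomials that form a partition of unity at scale $\delta$, and so count the rows near each point. The acceptance probability of a test on independent draws from $p$ is a polynomial in $p$, but such a test needs $\Omega(1/\delta^2)$ draws. We need degree close to $1/\delta$.

To distinguish two given distributions, it is enough to examine the probability $p(S)$ of one event, and a univariate polynomial of degree about $1/\delta$ can do this. The difficulty is to combine many such tests, since the OR of $\Lambda$ bits has approximate degree $\Theta(\sqrt\Lambda)$~\cite{NS94}. Our polynomials, however, only have to be correct at the $n$ rows. This suggests the probabilistic polynomials for OR, which subsample the inputs at geometric rates~\cite{BRS91,Tarui93,ABFR94}. Those require Boolean inputs, while a row may lie near the threshold of very many tests at once.

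We handle this by moving the threshold slightly from one sampling rate to the next. If no test in a sparse sample clears its threshold, then few tests in the next sample can even be near theirs. If some test does clear it, then all later samples are multiplied by zero. Either way, a short inclusion--exclusion formula is exact. See Section~\ref{sec:structure}.

\paragraph{Cover}
To choose the tests, we need a short list that contains an approximation of each row. Diakonikolas and Kane~\cite{DK20} showed that moments of logarithmic degree yield such lists, of quasi-polynomial size. We give a short proof of the version we use, by way of Littlestone's mistake-bound algorithm~\cite{Lit88}. See Section~\ref{sec:cover}.

\paragraph{Learning}
Recovering the rows to accuracy $\delta$ does not give a good hypothesis unless $n\delta^2$ is small. It does, however, confine the unknown distribution to a small convex family. Consider the square root of the joint law of the $n$ balls, which is a tensor product of $n$ unit vectors. Almost all of its norm lies on basis vectors that differ from our estimate in about $n\delta^2$ factors. Their span has dimension $\exp(\tilde O(n\delta^2))$.

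We maximize the likelihood over positive semidefinite forms on this span, a kind of model studied in~\cite{RC21} (see also~\cite{PSD26}). The problem is convex, and the likelihood of a histogram can be computed from permanents~\cite{JSV04}. The total time is $\exp(\tilde O(1/\delta+n\delta^2))$, and we take $\delta$ of order $n^{-1/3}$. The second stage uses the samples themselves and not just their moments, which is why Theorem~\ref{thm:moments}(b) does not limit it. See Section~\ref{sec:learn}.

\section{Preliminaries}

\subsection{Parameters}\label{sec:params}
Throughout, $n,k\ge2$ and $\delta,\ve\in(0,1/2]$. All implied constants are absolute. Given $\delta$, we set
\[J=\lceil\log_2(4/\delta)\rceil,\qquad r=\frac{\delta}{200\sqrt J}.\]

\subsection{Definitions}
Let $\Delta_k$ be the set of distributions on $[k]$. For $a\in[k]^n$, write $\hist(a)=\sum_i e_{a_i}$.

\begin{definition}
The \emph{$(n,k)$-PMD with rows} $p_1,\dots,p_n\in\Delta_k$ is the law of $X=\hist(a)$ for $a\sim p_1\otimes\dots\otimes p_n$. For a multi-index $u$, its \emph{moment} is $\E[X^u]$ and its \emph{power sum} is $M_u=\sum_i p_i^u$. Both have \emph{degree} $|u|=\sum_a u_a$.
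\end{definition}

\begin{definition}
The \emph{Hellinger distance} is $h(p,q)=\|\sqrt p-\sqrt q\|_2$. For $S\subseteq[k]$, the \emph{angle} of $p$ at $S$ is $\theta_S(p)=\arcsin\sqrt{p(S)}\in[0,\pi/2]$.
\end{definition}

The \emph{norm} $\|g\|$ of a polynomial is the sum of the absolute values of its coefficients. It is submultiplicative. If the power sums up to the degree of $g$ are known to within $\tau$, then $\sum_i g(p_i)$ is known to within $\tau\|g\|$.

\section{Structure of PMDs}\label{sec:structure}

We prove a robust and algorithmic form of Theorem~\ref{thm:structure}.

\begin{theorem}\label{thm:robust}
Let $\mathcal C$ be a list of $L\ge2$ points of $\Delta_k$, and let $\lambda=\ln(nL/\delta)$. There are $d=\Theta(\lambda^{10}/\delta)$, $\tau=k^{-O(d)}$ and a randomized algorithm, running in time $k^{O(d)}$, with the following property. Suppose that every row of an $(n,k)$-PMD is within Hellinger distance $r/4$ of a point of $\mathcal C$. Given $\mathcal C$ and the power sums of degree at most $d$ to within $\tau$, the algorithm outputs, with probability at least $0.99$, a list that is $\delta$-matched with the rows.
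\end{theorem}

The proof has three steps. The lemmas are proved in Appendix~\ref{app:structure}.

\paragraph{Step 1}
We replace Hellinger distance by a maximum of one-dimensional tests. The next lemma is a form of the reverse data processing inequality of~\cite{BNOP21,PJL23}.

\begin{lemma}\label{lem:tests}
For all $p,q\in\Delta_k$ and $S\subseteq[k]$, we have $|\theta_S(p)-\theta_S(q)|\le2h(p,q)$. If $h(p,q)\ge\delta/2$, then one can efficiently find $S$ with $|\theta_S(p)-\theta_S(q)|\ge25r$.
\end{lemma}

Let $\mathcal S$ consist of the empty set and one such set for each pair of points of $\mathcal C$ at Hellinger distance at least $\delta/2$. Then $|\mathcal S|\le L^2$. Define the pseudometric
\[\rho(p,q)=\max_{S\in\mathcal S}|\theta_S(p)-\theta_S(q)|.\]

\paragraph{Step 2}
We build a partition of unity at scale $r$ for $\rho$. The main tool is a low-degree rule that selects one of many inputs, even when many of them lie strictly between $0$ and $1$.

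\begin{lemma}[Selection Lemma]\label{lem:select}
Let $Y$ be a set of size at most $\Lambda$, let $m=\lceil\log_2\Lambda\rceil+1$, and let $s\ge1$ be an integer. There are random polynomials $F_\bot$ and $(F_y)_{y\in Y}$ in variables $(t_{j,y})_{j\in[m],y\in Y}$, of degree at most $ms+1$ and norm at most $m(\Lambda+1)^{ms}$, with the following property. Fix a chain $Y\supseteq A_0\supseteq\dots\supseteq A_m$, and call $t$ \emph{admissible} if
\[\mathbf 1[y\in A_j]\le t_{j,y}\le\mathbf 1[y\in A_{j-1}]\qquad\text{for all }j,y.\]
With probability at least $1-2m(2/3)^s$, for every admissible $t$:
\begin{enumerate}
\item the values $F_\bot(t)$ and $F_y(t)$ are nonnegative and sum to $1$;
\item $F_y(t)=0$ for $y\notin A_0$;
\item $F_\bot(t)=0$ if $A_m\ne\emptyset$.
\end{enumerate}
\end{lemma}

We apply this twice. With $Y=\mathcal S$, it decides whether a row is near a given point of $\mathcal C$. With $Y=\mathcal C$, it divides the row among the nearby points.

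\begin{lemma}\label{lem:partition}
From $\mathcal C$, $n$ and $\delta$ alone, one can construct in time $k^{O(d)}$ random polynomials $(\phi_c)_{c\in\mathcal C}$, of degree at most $d=\Theta(\lambda^{10}/\delta)$ and norm $k^{O(d)}$, with the following property. Under the hypothesis of Theorem~\ref{thm:robust}, with probability at least $0.99$, there are numbers $W_{ic}$ such that
\begin{equation}\label{eq:W}
W_{ic}\ge0,\qquad\sum_c W_{ic}=1,\qquad W_{ic}=0\ \text{ unless }\ \rho(p_i,c)\le r,
\end{equation}
and $|\phi_c(p_i)-W_{ic}|\le1/(8nL^2)$ for all $i$ and $c$.
\end{lemma}

\paragraph{Step 3}
The power sums now tell us the fractional loads $w_c=\sum_iW_{ic}$. We round them to integers without moving any row far.

\begin{lemma}\label{lem:round}
Suppose that~\eqref{eq:W} holds. Given $\hat w$ with $\|\hat w-w\|_1\le1/(4L)$, one can efficiently find $n$ points of $\mathcal C$, with repetitions allowed, that can be paired with the rows at $\rho$-distance at most $21r$.
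\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Let $\hat w_c$ be the estimate of $\sum_i\phi_c(p_i)$ obtained from the power sums. For a suitable $\tau=k^{-O(d)}$, its error is at most $1/(8L^2)$. Lemma~\ref{lem:partition} then gives $\|\hat w-w\|_1\le1/(4L)$, and we apply Lemma~\ref{lem:round}. Suppose that row $p$ is paired with $z$, and choose $c\in\mathcal C$ with $h(p,c)\le r/4$. Then $\rho(c,z)\le r/2+21r<25r$, so $h(c,z)<\delta/2$ by the choice of $\mathcal S$. Hence $h(p,z)\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:structure} and~\ref{thm:moments}(a)]
PMDs with the same moments up to degree $d$ have the same power sums up to degree $d$ (Lemma~\ref{lem:estimate} below). Let $\mathcal C$ list the $2n$ rows of the two PMDs, and run the algorithm of Theorem~\ref{thm:robust} with accuracy $\delta/2$ on the common power sums. With probability at least $0.98$, its output is $\delta/2$-matched with both lists of rows. This proves Theorem~\ref{thm:structure}. For Theorem~\ref{thm:moments}(a), take $\delta=\ve/\sqrt n$ and use Fact~\ref{fact:hell}.
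\end{proof}

\section{Covers for the Rows}\label{sec:cover}

The list required by Theorem~\ref{thm:robust} can itself be computed from power sums. The following is a variant of the main theorem of~\cite{DK20}.

\begin{lemma}\label{lem:cover}
Let $\alpha\in(0,1/2]$. Given the power sums of degree $O(\log n)$ to within $(\alpha/k)^{O(\log n)}$, one can compute a list $\mathcal C\subseteq\Delta_k$ that contains a point within Hellinger distance $\alpha$ of each row. The size of the list and the running time are $(k/\alpha)^{O(\log^2n)}$.
\end{lemma}

The vectors of low-degree monomials of the rows lie near a subspace of dimension at most $n$, which we can compute. We view a row as a function of its coordinate, to be learned online. A complete mistake tree of depth $t$ would produce $2^t$ linearly independent vectors in the subspace. So every row is determined by at most $\log_2n$ corrections, and we list all possible sets of corrections. Appendix~\ref{app:cover} has the details.

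\section{Learning PMDs}\label{sec:learn}

The lemmas of this section are proved in Appendix~\ref{app:learn}. We first pass from samples to power sums.

\begin{lemma}\label{lem:estimate}
The power sums of degree at most $d$ are determined by $n$ and the moments of degree at most $d$. With $(nk)^{O(d)}/\tau^2$ samples and time, all of them can be estimated to within $\tau$, with probability at least $0.99$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rows}]
Use Lemmas~\ref{lem:estimate} and~\ref{lem:cover} with $\alpha=r/4$ to obtain $\mathcal C$. Then $\lambda=\polylog(nk/\delta)$. Use Lemma~\ref{lem:estimate} again to supply the input of Theorem~\ref{thm:robust}. The total cost is $(nk)^{O(d)}$ with $d=\polylog(nk/\delta)/\delta$, and the failure probability is at most $0.03$.
\end{proof}

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\begin{enumerate}
\item Estimate the power sums, and compute a list of candidate rows.
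\item Build a polynomial partition of unity on the list. Estimate its loads, and round them to rows $q_1,\dots,q_n$ of Hellinger accuracy $n^{-1/3}/2$.
\item Form the span of the tensor products that differ from $\bigotimes_i\sqrt{q_i}$ in at most $D$ factors.
\item Maximize the likelihood of fresh samples over positive semidefinite forms on this span.
\end{enumerate}
\end{minipage}}
\caption{Outline of the algorithm of Theorem~\ref{thm:learn}.}\label{fig:alg}
\end{figure}

We turn to Theorem~\ref{thm:learn}, whose algorithm is outlined in Figure~\ref{fig:alg}. Suppose that we know $q_1,\dots,q_n$ with $\sum_ih(p_i,q_i)^2\le H$, for some ordering of the unknown rows. Set
\[\beta=\frac{\ve^2}{2000},\qquad\kappa=\frac{\beta}{\ln(k^n/\beta)},\qquad D=\lceil2H+2\log_2(1/\kappa)\rceil.\]
For each $i$, complete $v_{i,0}=\sqrt{q_i}$ to an orthonormal basis $v_{i,0},\dots,v_{i,k-1}$ of $\R^k$. The vectors $v_u=\bigotimes_iv_{i,u_i}$ form an orthonormal basis of $\R^{[k]^n}$. Let $\mathcal U$ be the set of $u$ with at most $D$ nonzero entries, and let $N=|\mathcal U|\le\min\{(nk)^D,k^n\}$. For each histogram $x$, define the $N\times N$ matrix
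\[E_x(u,u')=\sum_{a:\,\hist(a)=x}v_u(a)\,v_{u'}(a),\qquad u,u'\in\mathcal U.\]
These matrices are positive semidefinite and sum to the identity. So every positive semidefinite $A$ of trace $1$ defines a distribution
\[P_A(x)=\tr(AE_x).\]
These are our hypotheses. One of them is close to $P$, and all of them can be sampled and evaluated.

\begin{lemma}\label{lem:approx}
There is a unit vector $\psi\in\R^{\mathcal U}$ with $\dtv(P,P_{\psi\psi^T})\le\kappa$.
\end{lemma}

\begin{lemma}\label{lem:compute}
One can sample from $P_A$ in time $\poly(N)$. Given $x$ and $\gamma\in(0,1)$, one can compute all entries of $E_x$ to within $\gamma\tr E_x$, with probability at least $1-\gamma$, in time $\poly(N/\gamma)$.
\end{lemma}

The approximation error $\kappa$ is much larger than $1/N$, so the fitting procedure must not amplify it by a power of $N$. The logarithmic loss amplifies it only by $O(\log(N/\beta))$.

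\begin{lemma}\label{lem:fit}
With $\poly(N/\ve)$ samples and time, one can find $A\succeq(\beta/N)I$ of trace $1$ such that $\dtv(P,P_A)\le\ve$ with probability at least $0.99$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Apply Theorem~\ref{thm:rows} with $\delta=n^{-1/3}/2$. If it succeeds, we may take $H=n^{1/3}$, so that $\ln N\le D\ln(nk)\le n^{1/3}\polylog(nk/\ve)$. Output the hypothesis $P_A$ of Lemma~\ref{lem:fit}. Lemma~\ref{lem:compute} gives the sampler. It also gives $P_A(x)$ to relative error $\gamma N^2/\beta$, because $P_A(x)\ge(\beta/N)\tr E_x$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

For Theorem~\ref{thm:moments}(b), we arrange the bins in a cycle and let $m$ balls choose between the two ends of each edge. The histogram does not change if the same amount of flow is added around the whole cycle. We construct two laws for the flow on an edge whose first $2m$ moments differ exactly by a shift of $1/2$. The moments of the histogram cannot see this shift. The histogram does, however, determine the average flow modulo $1$, and this average is concentrated once the cycle is much longer than $m$.

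For Theorem~\ref{thm:lower}, we embed a torus in $\Delta_k$ and take the rows from one of two cosets of a finite subgroup. The cosets are far apart, but no trigonometric polynomial of low degree distinguishes them. All rows are within a constant factor of uniform, which makes the remaining terms of the Fourier transform tiny. Both proofs are in Appendix~\ref{app:lower}.

\begin{thebibliography}{DDKT16}
\bibitem[ABFR94]{ABFR94} J.~Aspnes, R.~Beigel, M.~Furst and S.~Rudich. The expressive power of voting polynomials. \emph{Combinatorica}, 1994.
\bibitem[BNOP21]{BNOP21} A.~Bhatt, B.~Nazer, O.~Ordentlich and Y.~Polyanskiy. Information-distilling quantizers. arXiv:1812.03031.
\bibitem[BRS91]{BRS91} R.~Beigel, N.~Reingold and D.~Spielman. The perceptron strikes back. \emph{Structure in Complexity Theory}, 1991.
\bibitem[DDKT16]{DDKT16} C.~Daskalakis, A.~De, G.~Kamath and C.~Tzamos. A size-free CLT for Poisson multinomials and its applications. \emph{STOC}, 2016.
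\bibitem[DK20]{DK20} I.~Diakonikolas and D.~Kane. Small covers for near-zero sets of polynomials and learning latent variable models. \emph{FOCS}, 2020.
\bibitem[DKS16a]{DKS16a} I.~Diakonikolas, D.~Kane and A.~Stewart. The Fourier transform of Poisson multinomial distributions and its algorithmic applications. \emph{STOC}, 2016.
\bibitem[DKS16b]{DKS16b} I.~Diakonikolas, D.~Kane and A.~Stewart. Properly learning Poisson binomial distributions in almost polynomial time. \emph{COLT}, 2016.
\bibitem[DKT15]{DKT15} C.~Daskalakis, G.~Kamath and C.~Tzamos. On the structure, covering, and learning of Poisson multinomial distributions. \emph{FOCS}, 2015.
\bibitem[JSV04]{JSV04} M.~Jerrum, A.~Sinclair and E.~Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. \emph{J.~ACM}, 2004.
\bibitem[KV17]{KV17} W.~Kong and G.~Valiant. Spectrum estimation from samples. \emph{Annals of Statistics}, 2017.
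\bibitem[Lit88]{Lit88} N.~Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. \emph{Machine Learning}, 1988.
\bibitem[LRSS15]{LRSS15} J.~Li, Y.~Rabani, L.~Schulman and C.~Swamy. Learning arbitrary statistical mixtures of discrete distributions. \emph{STOC}, 2015.
\bibitem[NS94]{NS94} N.~Nisan and M.~Szegedy. On the degree of Boolean functions as real polynomials. \emph{Computational Complexity}, 1994.
\bibitem[PJL23]{PJL23} A.~Pensia, V.~Jog and P.-L.~Loh. Communication-constrained hypothesis testing: optimality, robustness, and reverse data processing inequalities. arXiv:2206.02765.
\bibitem[PSD26]{PSD26} Learning Gaussian mixture models using PSD density fitting. arXiv:2612.38154, 2026.
\bibitem[RC21]{RC21} A.~Rudi and C.~Ciliberto. PSD representations for effective probability models. \emph{NeurIPS}, 2021.
\bibitem[Roo02]{Roos02} B.~Roos. Multinomial and Krawtchouk approximations to the generalized multinomial distribution. \emph{Theory of Probability and its Applications}, 2002.
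\bibitem[Tar93]{Tarui93} J.~Tarui. Probabilistic polynomials, $AC^0$ functions and the polynomial-time hierarchy. \emph{Theoretical Computer Science}, 1993.
\bibitem[TKV17]{TKV17} K.~Tian, W.~Kong and G.~Valiant. Learning populations of parameters. \emph{NeurIPS}, 2017.
\bibitem[Zin03]{Zin03} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. \emph{ICML}, 2003.
\end{thebibliography}

\appendix

\section{Useful Tools}

\subsection{Probability Metrics}
We use Pinsker's inequality, $\dtv\le\sqrt{\KL/2}$, and the following standard bounds.

\begin{fact}\label{fact:hell}
We have $h(p,q)^2\le\|p-q\|_1$, $\dtv(p,q)\le h(p,q)$, and $h(\bigotimes p_i,\bigotimes q_i)^2\le\sum_ih(p_i,q_i)^2$. In particular, two PMDs with $\delta$-matched rows are $\delta\sqrt n$-close in total variation distance.
\end{fact}

\subsection{Algorithmic Tools}

\begin{theorem}[\cite{JSV04}]\label{thm:jsv}
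The permanent of a nonnegative matrix can be approximated to a factor $1\pm\gamma$, with probability at least $1-\gamma'$, in time polynomial in the input size, $1/\gamma$ and $\log(1/\gamma')$.
\end{theorem}

\begin{theorem}[Online gradient descent~\cite{Zin03}]\label{thm:ogd}
Let $\mathcal K$ be a closed convex subset of a Euclidean space, of diameter at most $\sqrt2$. Let $g_1,\dots,g_T$ be any vectors of norm at most $G$. Let $A_1\in\mathcal K$, and let $A_{t+1}$ be the projection of $A_t-\sqrt{2/T}\,g_t/G$ onto $\mathcal K$. Then $\sum_t\langle g_t,A_t-A\rangle\le G\sqrt{2T}$ for all $A\in\mathcal K$.
\end{theorem}

\subsection{Threshold Polynomials}

\begin{lemma}\label{lem:threshold}
Let $\theta_0\in[0,\pi/2]$, $a\ge0$ and $\gamma,\xi\in(0,1/2)$. There is an explicit polynomial $T:[0,1]\to[0,1]$, of degree at most $d_0=O(\gamma^{-1}\log(1/\gamma\xi))$ and norm $2^{O(d_0)}$, such that for $\theta\in[0,\pi/2]$,
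\[T(\sin^2\theta)\le\xi\ \text{ if }|\theta-\theta_0|\le a,\qquad T(\sin^2\theta)\ge1-\xi\ \text{ if }|\theta-\theta_0|>a+\gamma.\]
\end{lemma}

\begin{proof}
Let $\chi$ be the even, $\pi$-periodic function that equals $\mathbf 1[|\theta-\theta_0|>a+\gamma/2]$ on $[0,\pi/2]$. On the interval $[\theta-\gamma/2,\theta+\gamma/2]$, it is identically $0$ in the first case of the lemma and identically $1$ in the second.

Convolve $\chi$ with the probability density on $[-\pi/2,\pi/2]$ proportional to $(\sin Bt/\sin t)^{2b}$, where $B=\lceil10/\gamma\rceil$ and $b=\lceil\log_4(B/\xi)\rceil$. The ratio $|\sin Bt/\sin t|$ is at least $2B/\pi$ for $|t|\le\pi/(2B)$. It is at most $\pi/\gamma\le B/\pi$ for $\gamma/2\le|t|\le\pi/2$. So the mass outside $[-\gamma/2,\gamma/2]$ is at most $B4^{-b}\le\xi$.

The convolution is an even, $\pi$-periodic trigonometric polynomial, and hence a polynomial $T$ of degree at most $d_0=bB$ in $\sin^2\theta$. Its coefficients in the basis of Chebyshev polynomials of $[0,1]$ are at most $2$ in absolute value. The $j$th of these polynomials has norm at most $6^j$, which gives the norm bound.
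\end{proof}

\section{Details from Section~\ref{sec:structure}}\label{app:structure}

\subsection{One-Dimensional Tests}

\begin{proof}[Proof of Lemma~\ref{lem:tests}]
Let $\omega=|\theta_S(p)-\theta_S(q)|$. By Cauchy--Schwarz,
\[\cos\omega=\sqrt{p(S)q(S)}+\sqrt{p(\bar S)q(\bar S)}\ge\langle\sqrt p,\sqrt q\rangle=1-h(p,q)^2/2.\]
So $2\sin(\omega/2)\le h(p,q)$, and hence $\omega\le2h(p,q)$.

Now let $h(p,q)\ge\delta/2$. For each $a$ with $p_a>q_a$, put $y_a=1-\sqrt{q_a/p_a}\in(0,1]$. After exchanging $p$ and $q$ if necessary, $\sum p_ay_a^2\ge\delta^2/8$, where the sum is over these $a$. The terms with $y_a\le2^{-J}\le\delta/4$ contribute at most $\delta^2/16$. So for some $j\in[J]$, the set $S=\{a:2^{-j}<y_a\le2^{1-j}\}$ satisfies $4^{1-j}p(S)\ge\delta^2/(16J)$. Also $\sqrt{q(S)}\le(1-2^{-j})\sqrt{p(S)}$. The derivative of $\arcsin$ is at least $1$, so
\[\theta_S(p)-\theta_S(q)\ge2^{-j}\sqrt{p(S)}\ge\frac{\delta}{8\sqrt J}=25r.\qedhere\]
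\end{proof}

\subsection{The Selection Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Order $Y$ arbitrarily. Choose independent sets $R_1,\dots,R_m\subseteq Y$, where $R_j$ contains each element independently with probability $2^{j-m}$. Thus $R_m=Y$. Put $R_0=\emptyset$. For $B\subseteq Y$, let
\[G_j[B]=\sum_{I\subseteq B,\ |I|\le s}(-1)^{|I|}\prod_{x\in I}t_{j,x}.\]
This has degree at most $s$ and norm at most $(\Lambda+1)^s$. It equals $\prod_{x\in B}(1-t_{j,x})$ whenever at most $s$ of these variables are nonzero. Define
\[F_\bot=\prod_{j=1}^mG_j[R_j],\qquad F_y=\sum_{j:\,y\in R_j}t_{j,y}\;G_j[\{x\in R_j:x<y\}]\prod_{i<j}G_i[R_i].\]
The bounds on degree and norm follow.

Call level $j$ \emph{bad} if $R_{j-1}\cap A_{j-1}=\emptyset$ and $|R_j\cap A_{j-1}|>s$. Let $\mu=2^{j-m}|A_{j-1}|$. Since $\E(3/2)^{|R_j\cap A_{j-1}|}\le e^{\mu/2}$, the second event has probability at most $e^{\mu/2}(2/3)^s$. For $j\ge2$, the first event is independent of the second and has probability at most $e^{-\mu/2}$. For $j=1$, we have $\mu\le1$. So with probability at least $1-2m(2/3)^s$, no level is bad. Assume this, and fix an admissible $t$.

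Let $j^*$ be the first level with $R_j\cap A_j\ne\emptyset$, or $j^*=m$ if there is none. For $j\le j^*$ we have $R_{j-1}\cap A_{j-1}=\emptyset$, so at most $s$ of the variables $t_{j,x}$ with $x\in R_j$ are nonzero. Every $G_j$ at these levels therefore equals the corresponding product. If $R_{j^*}\cap A_{j^*}\ne\emptyset$, then some $t_{j^*,x}$ with $x\in R_{j^*}$ equals $1$. In that case $G_{j^*}[R_{j^*}]=0$, and this factor occurs in every term that involves a later level.

Consequently, the values $F_\bot(t)$ and $F_y(t)$ do not change if we replace every $G_j[B]$ by $\prod_{x\in B}(1-t_{j,x})$. After this replacement they are the outcome probabilities of the following experiment. Go through the pairs $(j,y)$ with $y\in R_j$ in lexicographic order. At each pair, stop and output $y$ with probability $t_{j,y}$. If the experiment never stops, output $\bot$. This proves the first claim. The second holds because $t_{j,y}=0$ for $y\notin A_0$. The third holds because $R_m=Y$ and $t_{m,y}=1$ for $y\in A_m$.
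\end{proof}

\subsection{A Partition of Unity}

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
Let $\Lambda=L^2$, so that $m=O(\lambda)$. Choose $s=O(\lambda)$ such that
\[n(mL+1)\cdot2m(2/3)^s\le0.01.\]
Draw families $F$ and $F'$ from Lemma~\ref{lem:select}, for $Y=\mathcal S$ and $Y=\mathcal C$ respectively. When all variables lie in $[-2,2]$, each of these polynomials is $K$-Lipschitz in the $\ell_\infty$ norm, where
\[K=(ms+1)\,2^{ms+1}\,m(\Lambda+1)^{ms}=e^{O(\lambda^3)}.\]
Set $\gamma=r/(2m^2)$ and $\xi=1/(8nL^2K^2)$. For $0\le j\le m$, let $r_j=r-jm\gamma$, so that $r_0=r$ and $r_m=r/2$.

For $j,l\in[m]$, $c\in\mathcal C$ and $S\in\mathcal S$, let $T^{j,c}_{l,S}$ be the polynomial of Lemma~\ref{lem:threshold} with $\theta_0=\theta_S(c)$ and $a=r_j+(l-1)\gamma$. Define
\[b_{j,c}(p)=F_\bot\Big(\big(T^{j,c}_{l,S}(p(S))\big)_{l,S}\Big),\qquad\phi_c(p)=F'_c\Big(\big(b_{j,c'}(p)\big)_{j,c'}\Big).\]

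For each row $p$, consider the chain
\[B_j=\{c\in\mathcal C:\rho(p,c)\le r_j\},\qquad0\le j\le m,\]
and, for each $j\in[m]$ and $c\in\mathcal C$, the chain
\[A^{j,c}_l=\{S\in\mathcal S:|\theta_S(p)-\theta_S(c)|>r_j+l\gamma\},\qquad0\le l\le m.\]
These $n(mL+1)$ chains do not depend on $F$ or $F'$. So with probability at least $0.99$, the conclusion of Lemma~\ref{lem:select} holds for all of them. Assume this, and fix a row $p=p_i$.

The input of $F_\bot$ in $b_{j,c}(p)$ is within $\xi$ of an input admissible for $A^{j,c}$. So $b_{j,c}(p)$ is within $K\xi\le1$ of the value $b^*_{j,c}\in[0,1]$ of $F_\bot$ at that input. If $\rho(p,c)\le r_j$, then $A_0^{j,c}=\emptyset$ and $b^*_{j,c}=1$. If $\rho(p,c)>r_{j-1}=r_j+m\gamma$, then $A_m^{j,c}\ne\emptyset$ and $b^*_{j,c}=0$. Thus $b^*$ is admissible for the chain $B$.

Put $W_{ic}=F'_c(b^*)$. Some $c$ has $h(p,c)\le r/4$, and hence $\rho(p,c)\le r/2$. So $B_m\ne\emptyset$, and Lemma~\ref{lem:select} gives~\eqref{eq:W}. Moreover $|\phi_c(p)-W_{ic}|\le K^2\xi=1/(8nL^2)$.

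Since $1/\gamma=O(\lambda^{5/2}/\delta)$, the polynomials $T$ have degree at most $d_0=O(\lambda^{11/2}/\delta)$. So $\phi_c$ has degree at most $(ms+1)^2d_0=O(\lambda^{10}/\delta)$. As a polynomial in $p$, each $T(p(S))$ has norm $k^{O(d_0)}$, so $\|\phi_c\|=k^{O(d)}$ by submultiplicativity. The polynomials $F$ and $F'$ have $e^{O(\lambda^3)}$ terms, and there are at most $(k+1)^d$ monomials in $p$. So all the $\phi_c$ can be expanded in time $k^{O(d)}$.
\end{proof}

\subsection{Rounding the Loads}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
All distances in this proof are measured by $\rho$. Let $\eta=1/(4L)$. Choose a maximal subset $Z$ of $\{c:\hat w_c>\eta\}$ whose points are at pairwise distance greater than $4r$. Move the load of each $c\in\mathcal C$ to a nearest point of $Z$, and let $\mu_z$ be the resulting true load of $z$. We make two observations.
\begin{itemize}
\item We have $\mu_z\ge1$ for all $z\in Z$. Indeed $w_z>0$, so some row is within $r$ of $z$. All the mass of this row lies on points within $2r$ of $z$, and so moves to $z$.
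\item All the mass of a row ends within $7r$ of that row. Indeed, some $c$ has $W_{ic}\ge1/L$, and so $\hat w_c>\eta$. By maximality, $p_i$ is within $5r$ of $Z$. So every point that carries mass of $p_i$ is within $6r$ of $Z$.
\end{itemize}

Join two points of $Z$ if their distance is at most $14r$. The mass of each row lies in one connected component, so each component has integer load. Choose a rooted spanning tree of each component. Let $\sigma_z$ be the true load of the subtree of $z$. Its estimate $\hat\sigma_z$, computed from $\hat w$, has error at most $\eta$. Put $N_z=\lfloor\hat\sigma_z+\eta\rfloor$ and $f_z=\sigma_z-N_z$. Then $-2\eta\le f_z<1$, and $f_z=0$ at the roots. We output $z$ with multiplicity
\[n_z=N_z-\sum_{y\text{ child of }z}N_y=\mu_z-f_z+\sum_{y\text{ child of }z}f_y.\]
This is an integer greater than $-2\eta L=-1/2$, so it is nonnegative. The multiplicities sum to $n$.

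We check Hall's condition. Let $I$ be a set of rows, let $B$ be the set of points of $Z$ within $7r$ of a row in $I$, and let $B'$ consist of $B$ and the parents of its points. Then $\mu(B)\ge|I|$, and every point of $B'$ is within $21r$ of a row in $I$. In the sum $\sum_{z\in B'}n_z$, the term $-f_z$ cancels when the parent of $z$ is in $B'$, and vanishes when $z$ is a root. Any other $z\in B'$ lies outside $B$ and has $\mu_z-f_z>0$. The remaining terms $f_y$ sum to at least $-1/2$. Hence
\[\sum_{z\in B'}n_z\ge\mu(B)-1/2\ge|I|-1/2.\]
The left side is an integer, so it is at least $|I|$.
\end{proof}

\section{Details from Section~\ref{sec:cover}}\label{app:cover}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $t=\lfloor\log_2n\rfloor+1$, $\eta=\alpha^2/(2k)$ and $\xi=1/\lceil8(4/\eta)^t\rceil$. Let $\Psi(p)$ be the vector of all monomials of degree at most $t$, evaluated at $p$. We regard any vector $w$ with the same index set as a linear functional on polynomials of degree at most $t$ in variables $x_1,\dots,x_k$.

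\emph{A subspace near the rows.} The matrix $M=\sum_i\Psi(p_i)\Psi(p_i)^T$ has rank at most $n$, and its entries are power sums of degree at most $2t$. From entries accurate to $\xi^2/(2(k+1)^t)$, we obtain a symmetric $\hat M$ with $\|\hat M-M\|_{\rm op}\le\xi^2/2$. Let $V$ be the span of its top $n$ eigenvectors, or the whole space if its dimension is at most $n$. By Weyl's inequality, every unit vector $w\perp V$ satisfies
\[\langle w,\Psi(p_i)\rangle^2\le w^TMw\le2\|\hat M-M\|_{\rm op}\le\xi^2.\]
So each $\Psi(p_i)$ is within distance $\xi$ of $V$.

\emph{Constraints and rank.} A \emph{constraint} is a pair $(a,v)$, where $a\in[k]$ and $v\in[0,1]$ is a multiple of $\xi$. A set $B$ of constraints is \emph{feasible} if some $w\in V$ satisfies $w(1)\ge1/2$ and
\begin{equation}\label{eq:feas}
|w((x_a-v)g)|\le3\xi\|g\|\qquad\text{for all }(a,v)\in B\text{ and all }g\text{ of degree less than }t.
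\end{equation}
It suffices to check monomials $g$, so this is a linear program. Call $(a,v)$ \emph{true} for a row $p$ if $|p_a-v|\le\xi$. Any set of constraints that are true for $p$ is feasible, with $w$ the projection of $\Psi(p)$ onto $V$.

An infeasible set has \emph{rank} $-1$, and a feasible set has rank at least $0$. Recursively, for $j\ge0$, the set $B$ has rank at least $j+1$ if there are constraints $(a,v)$ and $(a,v')$ with $|v-v'|\ge\eta$ such that $B\cup\{(a,v)\}$ and $B\cup\{(a,v')\}$ both have rank at least $j$. Adding constraints cannot increase the rank.

\emph{The rank is less than $t$.} Otherwise there is a complete binary tree of depth $t$ made of such splits, in which the constraints on the path to each leaf $y$ are feasible, with some witness $w_y$. Let these constraints be $(a_s,v_s)$ for $s\in[t]$, let $v'_s$ be the values on the branches not taken, and put
\[g_y=\prod_{s=1}^t(x_{a_s}-v'_s).\]
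If $y'\ne y$, then the factor of $g_y$ at the node where the two paths separate is a constraint of $y'$. So $|w_{y'}(g_y)|\le3\xi2^{t-1}$ by~\eqref{eq:feas}. For $y'=y$, replacing $x_{a_s}$ by $v_s$ in one factor at a time gives
\[|w_y(g_y)|\ge\eta^t/2-3t\xi2^{t-1}.\]
Since $3\xi2^{t-1}(t+2^t)\le3\xi4^t<\eta^t/2$, the matrix $(w_{y'}(g_y))$ is strictly diagonally dominant. So the $2^t>n$ vectors $w_y\in V$ are linearly independent, a contradiction.

\emph{The list.} For each feasible $B$ with fewer than $t$ constraints, define $c_B\in[0,1]^k$ by letting $c_B(a)$ be a value $v$ that maximizes the rank of $B\cup\{(a,v)\}$. Let $\mathcal C$ consist of the Euclidean projections of these points onto $\Delta_k$. All the ranks involved can be computed from the feasibility of sets of at most $2t$ constraints. So the size of $\mathcal C$ and the running time are $(k/\xi)^{O(t)}=(k/\alpha)^{O(\log^2n)}$.

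Fix a row $p$. Starting from $B=\emptyset$, add a constraint that is true for $p$ whenever doing so lowers the rank. The rank stays nonnegative, so this stops with $|B|<t$. Now fix $a$, and let $(a,v)$ be true for $p$. Adding $(a,v)$ to $B$ preserves the rank, and therefore so does adding $(a,c_B(a))$. By the definition of rank, $|v-c_B(a)|<\eta$. Hence $\|p-c_B\|_\infty\le2\eta$. The projection of $c_B$ is within $2\eta\sqrt k$ of $p$ in $\ell_2$, and so within $2\eta k=\alpha^2$ in $\ell_1$. Fact~\ref{fact:hell} completes the proof.
\end{proof}

\section{Details from Section~\ref{sec:learn}}\label{app:learn}

\subsection{Estimating the Power Sums}

\begin{proof}[Proof of Lemma~\ref{lem:estimate}]
Work with polynomials in $t_1,\dots,t_k$ modulo terms of degree greater than $d$. Let
\[\Phi(t)=\E\prod_{a}\Big(1+\frac{t_a}{4n}\Big)^{X_a}=\prod_i\Big(1+\frac{\langle p_i,t\rangle}{4n}\Big).\]
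The first expression shows that $\Phi$ is determined by the moments of degree at most $d$. The second shows that for $1\le|u|\le d$, the coefficient of $t^u$ in $\log\Phi$ is
\[(-1)^{|u|-1}\frac{(|u|-1)!}{u!\,(4n)^{|u|}}\,M_u.\]
This proves the first claim.

Let $\hat\Phi$ be the empirical version of $\Phi$ from $T$ samples. For every histogram $X$, the product inside the expectation is within $e^{1/4}-1<1/2$ of the constant $1$ in norm. So the same holds for $\Phi$ and $\hat\Phi$, and the power series of the logarithm gives $\|\log\hat\Phi-\log\Phi\|\le2\|\hat\Phi-\Phi\|$. Each coefficient of $\hat\Phi$ is an average of variables in $[0,1]$, so $\E\|\hat\Phi-\Phi\|\le(k+1)^d/\sqrt T$. Also $(|u|-1)!/u!\ge1/d$. By Markov's inequality, with probability at least $0.99$, every $M_u$ is estimated to within $200d(4n)^d(k+1)^d/\sqrt T$.
\end{proof}

\subsection{Approximation by the Hypothesis Class}

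\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Let $\varphi=\bigotimes_i\sqrt{p_i}$. The numbers $\langle\varphi,v_u\rangle^2$ form a product distribution on $u$. Under it,
\[\Pr[u_i\ne0]=1-\langle\sqrt{p_i},\sqrt{q_i}\rangle^2\le h(p_i,q_i)^2.\]
So the number $\nu$ of nonzero entries of $u$ satisfies $\E2^\nu\le e^H$, and $\Pr[\nu>D]\le e^H2^{-D}\le\kappa^2$.

Let $\varphi'$ be the normalized projection of $\varphi$ onto the span of $\{v_u:u\in\mathcal U\}$, and let $\psi$ be its vector of coefficients. Then $\langle\varphi,\varphi'\rangle^2\ge1-\kappa^2$, and
\[\frac12\sum_a|\varphi(a)^2-\varphi'(a)^2|\le\frac12\|\varphi-\varphi'\|_2\|\varphi+\varphi'\|_2=\sqrt{1-\langle\varphi,\varphi'\rangle^2}\le\kappa.\]
The distributions $P$ and $P_{\psi\psi^T}$ are the images of $\varphi^2$ and $\varphi'^2$ under $\hist$.
\end{proof}

\subsection{Sampling and Evaluating a Hypothesis}

\begin{proof}[Proof of Lemma~\ref{lem:compute}]
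The distribution $P_A$ is the law of $\hist(a)$ when $a$ has probability $\sum_{u,u'}A_{uu'}v_u(a)v_{u'}(a)$. By orthonormality, a prefix $(a_1,\dots,a_j)$ has probability
\[\sum_{u,u'}A_{uu'}\prod_{i\le j}v_{i,u_i}(a_i)v_{i,u'_i}(a_i)\prod_{i>j}\mathbf 1[u_i=u'_i].\]
So we can draw $a$ one coordinate at a time. This takes time $\poly(N)$, since $N>n(k-1)$.

For the second claim, fix $u,u'\in\mathcal U$. Let $I$ be the set of at most $2D$ positions where either is nonzero, and let $Q_{-I}$ be the PMD with rows $(q_i)_{i\notin I}$. Then
\[E_x(u,u')=\sum_{a\in[k]^I}Q_{-I}\Big(x-\sum_{i\in I}e_{a_i}\Big)\prod_{i\in I}v_{i,u_i}(a_i)v_{i,u'_i}(a_i).\]
There are at most $N^2$ terms, because $N\ge k^{\min(D,n)}$. For a histogram $y$, the number $y!\,Q_{-I}(y)$ is the permanent of the matrix with rows $(q_i)_{i\notin I}$ in which column $a$ is repeated $y_a$ times. Approximate all these permanents to a factor $1\pm\gamma$ by Theorem~\ref{thm:jsv}, with total failure probability at most $\gamma$. The resulting error in $E_x(u,u')$ is at most
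\[\gamma\sum_{a:\,\hist(a)=x}|v_u(a)v_{u'}(a)|\le\gamma\sqrt{E_x(u,u)E_x(u',u')}\le\gamma\tr E_x.\qedhere\]
\end{proof}

\subsection{Maximizing the Likelihood}

\begin{proof}[Proof of Lemma~\ref{lem:fit}]
Let $\mathcal K$ be the set of symmetric matrices $A\succeq(\beta/N)I$ of trace $1$. Its diameter in Frobenius norm is at most $\sqrt2$. Put $\bar E_x=E_x/\tr E_x$, or $\bar E_x=I/N$ if $E_x=0$. The loss
\[\ell_x(A)=-\ln\tr(A\bar E_x)\]
is convex on $\mathcal K$ and takes values in $[0,\ln(N/\beta)]$. Its gradient $-\bar E_x/\tr(A\bar E_x)$ has norm at most $G=N/\beta$.

Run Theorem~\ref{thm:ogd} for $T=\lceil(G/\beta)^2\rceil$ steps. At step $t$, draw a fresh sample $x_t\sim P$ and estimate $\nabla\ell_{x_t}(A_t)$ using Lemma~\ref{lem:compute}. Let $g_t$ be the projection of this estimate onto the ball of radius $G$. With probability at least $1-\gamma$ the error is $O(\gamma NG^2)$, and it is never more than $2G$. So for a suitable $\gamma=\poly(\beta/N)$, the expected error is at most $\beta$. We output the average $\bar A$ of $A_1,\dots,A_T$. Write $R(A)=\E_{x\sim P}\,\ell_x(A)$. By convexity, for every fixed $A^*\in\mathcal K$,
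\begin{equation}\label{eq:risk}
\E R(\bar A)-R(A^*)\le\frac1T\sum_t\E\langle\nabla\ell_{x_t}(A_t),A_t-A^*\rangle\le G\sqrt{2/T}+\sqrt2\beta\le3\beta.
\end{equation}

Take $\psi$ from Lemma~\ref{lem:approx}, and put $P^*=P_{\psi\psi^T}$ and $A^*=(1-\beta)\psi\psi^T+\beta I/N$. Since $P_{A^*}\ge(1-\beta)P^*$, we have $\KL(P^*\|P_{A^*})\le2\beta$. Therefore
\begin{align*}
\KL(P^*\|P_{\bar A})&=\E_{x\sim P^*}[\ell_x(\bar A)-\ell_x(A^*)]+\KL(P^*\|P_{A^*})\\
&\le R(\bar A)-R(A^*)+2\kappa\ln(N/\beta)+2\beta.
\end{align*}
As $N\le k^n$, we have $\kappa\ln(N/\beta)\le\beta$. So by~\eqref{eq:risk}, this divergence has expectation at most $7\beta$. By Markov's and Pinsker's inequalities, with probability at least $0.99$,
\[\dtv(P,P_{\bar A})\le\kappa+\sqrt{350\beta}\le\ve.\qedhere\]
\end{proof}

\section{Details from Section~\ref{sec:lower}}\label{app:lower}

\subsection{Distant PMDs with Equal Moments}

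\begin{proof}[Proof of Theorem~\ref{thm:moments}(b)]
Let $m\ge1$, $N=2m+1$ and $k=200N$. For $\sigma\in\{0,1\}$, let $B$ be a $\mathrm{Binomial}(N,1/2)$ variable conditioned on $B\equiv\sigma\pmod2$, and let $Y=(B-\sigma)/2\in\{0,\dots,m\}$. The generating function of $Y$ has degree $m$, and at $w=y^2\ne0$ it equals
\[\frac{(1+y)^N+(-1)^\sigma(1-y)^N}{2^Ny^\sigma}.\]
It does not vanish at $w=0$. At any root we have $|1+y|=|1-y|$, so $y$ is imaginary and $w<0$. Hence $Y$ is distributed as a sum of $m$ independent Bernoulli variables.

For each $a\in\Z/k\Z$, take $m$ balls with these Bernoulli parameters, landing in bin $a$ on success and in bin $a+1$ on failure. This defines an $(mk,k)$-PMD with
\[X_a=m+Y_a-Y_{a-1}=m+(B_a-B_{a-1})/2,\]
where the pairs $(B_a,Y_a)$ are independent copies of $(B,Y)$. Since $\sum_j(-1)^j\binom Nj j^l=0$ for $l<N$, conditioning on the parity does not change the first $2m$ moments of $B$. So the moments of $X$ up to degree $2m$ do not depend on $\sigma$.

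Let $\bar Y=\frac1k\sum_aY_a$. The statistic
\[\frac1k\sum_{a=1}^k\sum_{b=1}^a(X_b-m)=\bar Y-Y_k\]
shows that $X$ determines $\bar Y$ modulo $1$. The variable $\bar Y$ has mean $N/4-\sigma/2$ and variance $N/(16k)$. Consider the event that $\bar Y-N/4$ is at distance less than $1/4$ from an integer. By Chebyshev's inequality, its probability is at least $1-N/k$ for $\sigma=0$ and at most $N/k$ for $\sigma=1$. So the total variation distance is at least $0.99$.

Given $n$, choose the largest $m$ with $mk\le n$, and add $n-mk$ balls that always land in bin $1$. Then $m$ and $k$ are both $\Theta(\sqrt n)$.
\end{proof}

\subsection{Nearby PMDs with Distant Rows}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Set
\[b=\lfloor1/(300\delta)\rfloor\ge100,\qquad s=\lfloor\ln(n/4)/\ln(6b)\rfloor\ge3,\qquad d=bs,\qquad k=4s.\]
Choose a prime $N$ with $(6b)^s<N\le2(6b)^s\le n/2$.

\emph{Two cosets.} The number of $u\in\Z^s$ with $\|u\|_1\le d$ is at most $2^s\binom{d+s}{s}\le(2e(b+1))^s<N$. Since $d<N$, each nonzero such $u$ is nonzero modulo $N$. By a union bound over a random choice, some $g\in\Z^s$ has $\langle u,g\rangle\not\equiv0\pmod N$ for all these nonzero $u$. Let $\Gamma$ be the subgroup of order $N$ of $(\R/2\pi\Z)^s$ generated by $2\pi g/N$. Every trigonometric polynomial of total degree at most $d$ has the same average on all cosets of $\Gamma$.

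Let $t=1/(13b)$. A Euclidean ball of radius $t\sqrt s$ has volume at most $(2\pi e)^{s/2}t^s$, so it covers at most a $t^s$ fraction of the torus. Since $Nt^s<1$, some coset $\Gamma'$ is at distance at least $t\sqrt s$ from $\Gamma$.

\emph{Two PMDs.} For $\theta$ in the torus, let $p(\theta)\in\Delta_k$ have the entries
\[\frac{1\pm\frac12\cos\theta_j}{4s},\qquad\frac{1\pm\frac12\sin\theta_j}{4s},\qquad j\in[s].\]
All entries are at most $3/(8s)$. So for $\theta\in\Gamma$ and $\theta'\in\Gamma'$,
\[h(p(\theta),p(\theta'))^2\ge\frac{2s}3\|p(\theta)-p(\theta')\|_2^2=\frac1{48s}\sum_j|e^{i\theta_j}-e^{i\theta'_j}|^2\ge\frac{t^2}{12\pi^2}>4\delta^2.\]
Let $P$ have $\lfloor n/N\rfloor$ copies of $p(\theta)$ for each $\theta\in\Gamma$, with its remaining rows uniform. Define $P'$ in the same way from $\Gamma'$. More than half of the rows of each come from its coset, so the two lists are not $2\delta$-matched. Their power sums agree up to degree $d$.

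\emph{Their distance.} Let $f(z)=\prod_i\langle p_i,z\rangle$ and $f'(z)$ be the two generating functions. Fix $z$ with all $|z_a|=1$, and put
\[z_0=\frac1k\sum_az_a,\qquad V=\frac1k\sum_a|z_a-z_0|^2=1-|z_0|^2.\]
Every row $p$ has $|kp_a-1|\le1/2$. Hence
\[|\langle p,z\rangle-z_0|\le\sqrt V/2,\qquad1-|\langle p,z\rangle|^2=\frac12\sum_{a,a'}p_ap_{a'}|z_a-z_{a'}|^2\ge V/4.\]

If $V\ge n^{-1/2}$, then $|f(z)|$ and $|f'(z)|$ are at most $e^{-\sqrt n/8}$. This is at most $n^{-d/4}$, because $d\ln n\le n^{1/3}\ln^2n/300\le\sqrt n/2$.

If $V<n^{-1/2}$, write $\langle p_i,z\rangle=z_0(1+y_i)$, where $|y_i|\le n^{-1/4}$. Expand $\sum_i\log(1+y_i)$ in powers of the $y_i$. The terms of degree at most $d$ are the same for $P$ and $P'$. The two tails total at most $4n\cdot n^{-(d+1)/4}\le n^{1-d/4}$.

In both cases, $|f(z)-f'(z)|\le2n^{1-d/4}$. There are at most $(n+1)^k$ histograms, so Cauchy--Schwarz and Parseval's identity give
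\[\dtv(P,P')\le(n+1)^{k/2}\,n^{1-d/4}\le n^{-d/5},\]
where we used $k\le d/25$ and $d\ge300$.

No list is $\delta$-matched with the rows of both $P$ and $P'$. So an algorithm as in the theorem distinguishes them with advantage $1/3$, and needs at least $n^{d/5}/3$ samples. Finally, $d=\Omega(\log n/(\delta\log(1/\delta)))$.
\end{proof}

\end{document}
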